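\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\title{Curve-counting invariants of Calabi-Yau orbifolds beyond the hard Lefschetz condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\C}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\DD}{\mathbb D}
\newcommand{\X}{\mathcal X}
\newcommand{\A}{\mathcal A}
\newcommand{\OO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\DT}{\operatorname{DT}}
\newcommand{\PT}{\operatorname{PT}}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\Quot}{\operatorname{Quot}}
\newcommand{\Coh}{\operatorname{Coh}}
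\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\lead}{\operatorname{lead}}
\newcommand{\lra}{\longrightarrow}

\begin{document}

\begin{abstract}
We extend Bridgeland's DT/PT correspondence and rationality theorem to all
curve classes on all projective Calabi-Yau orbifolds of dimension three. Both
statements hold after a change of variables built from invariants of points.
Without it, they hold curve by curve if and only if the orbifold is hard
Lefschetz; on every other orbifold some curve has a transcendental reduced DT
series. When the stabilizers are abelian we determine exactly which
multi-regular curve classes have a rational reduced series.
\end{abstract}
\maketitle

\section{Introduction}

Bridgeland \cite[Theorem 1.1]{Br} proved that the reduced Donaldson-Thomas
(DT) series of a curve class on a smooth projective Calabi-Yau threefold
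equals its stable pair (PT) series, and is the expansion of a rational
function invariant under $q\leftrightarrow q^{-1}$. Beentjes, Calabrese and
Rennemo \cite{BCR} extended this to orbifolds under two hypotheses: the
orbifold is hard Lefschetz, and the curve class is multi-regular. The first
hypothesis excludes, for example, every isolated orbifold point. In this paper
we find the form that the theorem takes without either hypothesis, and we
decide when the original form survives.

Let $\X$ be a \emph{Calabi-Yau orbifold}: a smooth irreducible Deligne-Mumford
stack of dimension three over $\C$, with trivial generic stabilizer and
projective coarse space, such that $\omega_\X\cong\OO_\X$ and
$H^1(\X,\OO_\X)=0$. Let $N$ be its Grothendieck group modulo the kernel of the
Euler form $\chi(-,-)$. Let $N_0\subset N_{\leq1}\subset N$ be the subgroups
spanned by sheaves of dimension $0$ and $\leq 1$, and put
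$N_1=N_{\leq1}/N_0$. We use the commutative ring
\[R=\bigoplus_{v\in N}\QQ\cdot x^v,\qquad x^u x^v=(-1)^{\chi(u,v)}x^{u+v},\]
and a completion $\hat R$ of it (Section \ref{rings}). A basis of $N$
identifies $R$ with a ring of Laurent polynomials. A series is \emph{rational}
if it lies in the fraction field of $R$, and \emph{algebraic} if it is
algebraic over that field.

For $\alpha\in N_{\leq1}$ let $\Hilb(\alpha)$ be the Hilbert scheme of
substacks of class $\alpha$. Let $\Hilb^\sharp(\alpha)$ be the space of stable
pairs $\OO_\X\to F$ with $[F]=\alpha$; thus $F$ is pure of dimension one and
the cokernel has dimension zero. Their Euler characteristics, weighted by the
Behrend function \cite{Be}, are the invariants $\DT(\alpha)$ and
$\PT(\alpha)$. For $\beta\in N_1$ set
\[\DT_\beta=\sum_{\alpha\in\beta}(-1)^{\chi(\alpha)}\DT(\alpha)x^\alpha,\qquad
\PT_\beta=\sum_{\alpha\in\beta}(-1)^{\chi(\alpha)}\PT(\alpha)x^\alpha,\]
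where $\chi(\alpha)=\chi(\OO_\X,\alpha)$. The reduced series is
$\DT'_\beta=\DT_\beta/\DT_0$. If $\X$ is a variety these are the usual series
evaluated at $-q$.

A substack or stable pair determines a Cohen-Macaulay curve $C\subset\X$, with
which it agrees away from finitely many points. Integrating the same Behrend
functions over the loci where $C$ is fixed gives series $\DT_C$, $\PT_C$ and
$\DT'_C=\DT_C/\DT_0$.

Finally, for a vector bundle $V$ on $\X$, we count zero-dimensional quotients:
\[Z(V)=\sum_{c\in N_0}(-1)^{\chi(V,c)}\,e\big(\Quot(V,c),\nu\big)\,x^c .\]
Here $e(-,\nu)$ is again the Behrend-weighted Euler characteristic, so that
$Z(\OO_\X)=\DT_0$.

\begin{thm}\label{main}
Let $\X$ be any Calabi-Yau orbifold. Then $Z$ extends to a homomorphism
$N\to\hat R^\times$, and the substitution
\[x^v\longmapsto y^v=x^v/Z(v)\]
is an automorphism of $\hat R$. For every $\beta\in N_1$ and every
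Cohen-Macaulay curve $C\subset\X$:
\begin{itemize}
\item[(a)] there are equalities of series
\[\DT'_\beta(x)=\PT_\beta(y),\qquad \DT'_C(x)=\PT_C(y);\]
\item[(b)] the series $\DT'_\beta$ is the expansion of a rational function
$f_\beta(y)$. The involution $y^v\mapsto y^{\DD v}$ given by the duality
$\DD=\mathbf R\mathcal Hom(-,\OO_\X)[2]$ takes $f_\beta$ to $f_{\DD\beta}$.
\end{itemize}
\end{thm}

Part (a) says that each stable pair carries its own MacMahon factor:
\[\DT_\beta=\sum_{\alpha\in\beta}(-1)^{\chi(\alpha)}\PT(\alpha)\,
Z\big([\OO_\X]-\alpha\big)\,x^\alpha .\]
Call a class $v$ \emph{neutral} if $\chi(v,N_0)=0$. We shall see that then
$Z(v)=1$. Under the hypotheses of \cite{Br} or \cite{BCR} all
$\alpha\in\beta$ are neutral, so $y^\alpha=x^\alpha$ and we recover their
results.

One would like to dispense with the change of variables, at least in part (b).
Our second result says exactly when this can be done. An element $g$ of the
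stabilizer $G_p$ of a point $p$ will be called \emph{isolated} if it has no
eigenvalue $1$ on $T_p\X$. The hard Lefschetz condition says that there are no
isolated elements. An \emph{ordinary curve} is an integral curve in $\X$ with
trivial generic stabilizer.

\begin{thm}\label{iff}
For a Calabi-Yau orbifold $\X$ the following are equivalent:
\begin{itemize}
\item[(i)] $\X$ is hard Lefschetz;
\item[(ii)] $\DT'_C=\PT_C$ for every ordinary curve $C$;
\item[(iii)] $\DT'_C$ is rational for every ordinary curve $C$;
\item[(iv)] $\DT'_C$ is algebraic for every ordinary curve $C$;
\item[(v)] $Z(c)$ is algebraic for every $c\in N_0$.
\end{itemize}
\end{thm}

The transcendental contributions might conceivably cancel in the sum over a
whole curve class. For abelian stabilizers we show that this happens only for
the trivial reason. Multi-regular classes are defined in Section
\ref{classes}; if the orbifold points are isolated then the stabilizers are
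cyclic and every class is multi-regular.

\begin{thm}\label{class}
Suppose that every isolated element is central in its stabilizer group, as is
the case if the stabilizers are abelian. For a multi-regular class
$\beta\in N_1$ the following are equivalent:
\begin{itemize}
\item[(i)] every $\alpha\in\beta$ with $\PT(\alpha)\neq0$ is neutral;
\item[(ii)] $\DT'_\beta=\PT_\beta$;
\item[(iii)] $\DT'_\beta$ is rational;
\item[(iv)] $\DT'_\beta$ is algebraic.
\end{itemize}
\end{thm}

For example, $\DT'_\beta$ is transcendental for the class of lowest degree on
a general hypersurface of degree $18$ in $\PP(1,1,1,6,9)$; see Section
\ref{example}. We have not been able to remove the centrality assumption from
Theorem \ref{class}. Theorems \ref{main} and \ref{iff} make no assumption on
the stabilizers.

The closest earlier work is \cite{BCR}, and we rely on it for two things. One
is the Hall algebra of an orbifold with its integration map, which builds on
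\cite{JS,B1,To}. The other is the rationality and symmetry of $\PT_\beta$,
which is proved there for all Calabi-Yau orbifolds, and through which part (b)
of Theorem \ref{main} follows from part (a). The wall-crossing identity behind
part (a) is also the one used in \cite{Br,To,BCR}. Our addition to it is the
evaluation of the resulting automorphism when the Euler form does not vanish.
The idea of expressing such automorphisms by framed moduli spaces comes from
the theory of quivers \cite{Re,Na,B2}. On varieties, the correspondence for a
fixed curve is due to Ricolfi \cite{Ri} and Oberdieck \cite{Ob}. Extensions of
Bridgeland's theorem in other directions can be found in \cite{To,Pa,KLT,AJ}.

Most of our work goes into Theorems \ref{iff} and \ref{class}. Young \cite{Yo}
observed that the series counting points on $[\C^3/\mu_3]$ does not seem to
have a simple product formula, so we avoid computing $Z$. Instead we follow the
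vertices of its Newton polyhedron, and use the fact that an algebraic series
has only finitely many possible leading exponents.

\smallskip
\noindent{\bf Notation.} We write $\OO=\OO_\X$, and fix a divisor $A$ pulled
back from a very ample divisor on the coarse space. The \emph{exponents} of a
series are the classes $v$ for which $x^v$ has nonzero coefficient.

\section{Preliminaries}

\subsection{Numerical classes}\label{classes}
The orbifold $\X$ is a quotient stack with the resolution property \cite{Kr},
so vector bundles span $N$. The Euler form is skew-symmetric by Serre duality,
and is nondegenerate on $N$ by definition.

The derived fibre of a class $v$ at a point $p$ is a virtual representation
$v_p$ of $G_p$. An irreducible representation $\rho$ defines a simple sheaf
$S_{p,\rho}$, and its multiplicity in $v_p$ is $\chi(v,S_{p,\rho})$. Hence
$v_p$ depends only on $v\in N$, and $v$ is neutral precisely when all $v_p$
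vanish. Write $\tr_{p,g}(v)$ for the trace of $g$ on $v_p$. It is locally
constant on the inertia stack.

A zero-dimensional sheaf $Q$ has a finite-dimensional stalk $Q(p)$ at $p$,
which is a representation of $G_p$. The Koszul resolution gives
\begin{equation}\label{koszul}
\tr_{p,g}([Q])=\det\big(1-g\,|\,T_p^*\X\big)\cdot\tr\big(g\,|\,Q(p)\big).
\end{equation}
In particular $\tr_{p,g}$ vanishes on $N_0$ unless $g$ is isolated. We call
$\beta\in N_1$ \emph{multi-regular} if $\tr_{p,g}(\beta)=0$ for all
non-isolated $g$. This includes the multi-regular classes of \cite{BCY}, those
of sheaves which are generically multiples of the regular representation. It
includes the class of an ordinary curve $C$, since each positive-dimensional
component of the inertia stack contains a pair $(p,g)$ with $p\notin C$. On a
hard Lefschetz orbifold every element of a multi-regular class is neutral.

By \cite{KV} there is a finite flat cover of $\X$ by a scheme. The direct
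image of its structure sheaf, summed with its dual, is a self-dual bundle $W$
whose fibres are multiples of the regular representations. Set
$\deg(v)=\chi(W,v)/\operatorname{rk}W$. On zero-dimensional sheaves
\[\deg(Q)=\sum_p \dim Q(p)/|G_p| .\]
The sheaves $S_{p,\rho}$ have only finitely many classes, so zero-dimensional
sheaves of bounded degree have only finitely many classes.

\subsection{Rings of series}\label{rings}
Give $R$ the Poisson bracket $\{x^u,x^v\}=\chi(u,v)\,x^ux^v$. For a
homomorphism $\theta\colon N\to\RR$ let $R_\theta$ consist of the formal sums
which, for each real $t$, have only finitely many exponents with
$\theta\geq t$. It is a Poisson algebra and an integral domain. We put
$\hat R=R_{-\deg}$.

If $\theta$ is injective then $R_\theta$ is a field. A nonzero element $f$
then has a \emph{leading exponent} $\lead_\theta(f)$, the one on which
$\theta$ is largest, and leading exponents add under multiplication.

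\subsection{The Hall algebra}
Let $\A$ be the abelian category of complexes $E$ with cohomology in degrees
$-1$ and $0$, such that $H^0(E)$ has dimension $\leq1$ and $H^{-1}(E)$ has no
nonzero subsheaf of dimension $\leq1$. We use the same letter for its moduli
stack. Let $\cP\subset\A$ be the open substack of zero-dimensional sheaves.

The motivic Hall algebra is spanned by symbols $[T\to\A]$, and $a*b$
parameterizes extensions with subobject from $a$ and quotient from $b$. We
complete it with respect to $\deg$. An element is \emph{regular} if each
graded piece is a combination of symbols with $T$ a scheme, the classes $\LL$
and $[\PP^n]$ being inverted. We use the following results of \cite{BCR}. They
do not assume the hard Lefschetz condition.

\begin{itemize}
\item[(H1)] The regular elements form a subalgebra, which is commutative
modulo $\LL-1$. The quotient has the Poisson bracket
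$\{a,b\}=(a*b-b*a)/(\LL-1)$, and
\[I\big([f\colon T\to\A_v]\big)=e(T,f^*\nu_\A)\,x^v\]
is a homomorphism of Poisson algebras from it to $\hat R$.
\item[(H2)] The element $\eta=(\LL-1)\log 1_\cP$ is regular. This is Joyce's
no-poles theorem.
\item[(H3)] The spaces $\Hilb(\alpha)$ and $\Hilb^\sharp(\alpha)$ are of
finite type. Sending $\OO\to F$ to its cone identifies their products with
$B\C^*$ with open substacks of $\A$. For fixed $\beta$, only finitely many
$\alpha\in\beta$ of degree less than a given bound have nonempty spaces.
\item[(H4)] One has $\PT_\beta=P/D$, where $P\in R$ and $D$ is a product of
factors $1-x^{2w}$. Each $w\in N_0$ has the form $\alpha\otimes\OO(kA)-\alpha$
with $\alpha\in N_{\leq1}$. As rational functions,
$\DD(\PT_\beta)=\PT_{\DD\beta}$.
\end{itemize}
Since the exponents of $D$ are even, (H4) is unaffected by the signs in our
product. The classes $w$ are neutral, because stabilizers act trivially on the
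fibres of $\OO(A)$.

\section{DT/PT correspondence}

By (H1) and (H2), conjugation by $1_\cP$ preserves regular elements, and
modulo $\LL-1$ it is $\exp\{\eta,-\}$. Therefore
\begin{equation}\label{conj}
I\big(1_\cP*a*1_\cP^{-1}\big)=\Gamma\big(I(a)\big),\qquad
\Gamma=\exp\{I(\eta),-\},
\end{equation}
for regular $a$. Here $\Gamma$ is a continuous Poisson automorphism of
$\hat R$. The exponents of $I(\eta)$ lie in $N_0$, so $\Gamma$ fixes $x^v$
whenever $v$ is neutral.

\subsection{Quot scheme identity}

\begin{lemma}\label{quot}
For every vector bundle $V$ one has $\Gamma(x^{-[V]})=x^{-[V]}\,Z(V)$.
\end{lemma}

\begin{proof}
The stack of maps $V\to Q$, with $Q\in\cP$ of class $c$, is a vector bundle of
rank $\chi(V,c)$ over $\cP_c$. It contains $\Quot(V,c)$ as an open substack.
The Behrend function of $\Quot(V,c)$ is therefore $(-1)^{\chi(V,c)}$ times the
pullback of $\nu_\A$, and the regular element
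$\cH_V=\sum_c[\Quot(V,c)\to\cP]$ satisfies $I(\cH_V)=Z(V)$.

For $a$ of class $c$ put $a^V=\LL^{\chi(V,c)}a$. Factoring a map $V\to Q$
through its image gives $1_\cP^V=\cH_V*1_\cP$, as in \cite[Lemma 4.3]{Br}.
Following \cite[Section 7.1]{Br}, adjoin to the Hall algebra of $\cP$ an
invertible element $u$ with $u*a=a^V*u$. Then
\[1_\cP*u^{-1}*1_\cP^{-1}=u^{-1}*1_\cP^V*1_\cP^{-1}=u^{-1}*\cH_V .\]
Modulo $\LL-1$ we have $\{u,a\}=\chi(V,c)\,ua$. Thus $I$ extends to a Poisson
homomorphism with $I(u)=x^{[V]}$, and \eqref{conj} applies to $a=u^{-1}$.
\end{proof}

The map $v\mapsto x^v/\Gamma(x^v)$ is a homomorphism $N\to\hat R^\times$, and
by the lemma it extends $Z$. This proves the first assertion of Theorem
\ref{main}, with $y^v=\Gamma(x^v)$.

\subsection{Stable pair identity}
Let $\cH$ and $\cH^\sharp$ be the regular elements defined by the maps to $\A$
from the Hilbert scheme and from the space of stable pairs. We restrict both
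to a fixed class $\beta$, or both to the constructible loci with a fixed
Cohen-Macaulay curve $C$.

\begin{lemma}\label{pair}
There is an identity $\cH*1_\cP=1_\cP*\cH^\sharp$.
\end{lemma}

\begin{proof}
Consider the objects $E\in\A$ such that $H^{-1}(E)$ is the ideal sheaf of a
substack $Y$ of dimension $\leq1$, and $Q=H^0(E)$ lies in $\cP$. These are
precisely the extensions $0\to I_Y[1]\to E\to Q\to0$, and this sequence is
determined by $E$.

Since $\Ext^i(Q,\OO)=0$ for $i\leq2$, the map $I_Y[1]\to\OO[1]$ extends to
$E$. So $E$ is the cone of a map $\OO\to F$ with image $\OO_Y$ and cokernel
$Q$. If $T\subset F$ is the largest zero-dimensional subsheaf, we get an exact
sequence in $\A$
\[0\lra T\lra E\lra[\OO\to F/T]\lra0\]
whose quotient is a stable pair. It is determined by $E$, because a stable
pair receives no nonzero map from $\cP$. Conversely, the cohomology sequence
shows that any extension of a stable pair by an object of $\cP$ is of the kind
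considered.

Neither sequence changes $\beta$ or $C$. By (H3), both sides of the identity
are thus $\LL-1$ times the class of the same groupoid of objects $E$, and only
finitely many terms contribute to each class.
\end{proof}

We can now prove Theorem \ref{main}. By (H3) and the definition of the product
in $R$ we have $I(\cH)=-x^{-[\OO]}\DT_\beta$ and
$I(\cH^\sharp)=-x^{-[\OO]}\PT_\beta$. Lemma \ref{pair}, equation \eqref{conj}
and Lemma \ref{quot} give
\[x^{-[\OO]}\DT_\beta=\Gamma\big(x^{-[\OO]}\PT_\beta\big)
=x^{-[\OO]}\DT_0\cdot\Gamma(\PT_\beta).\]
The same holds with $C$ in place of $\beta$. Hence
\begin{equation}\label{dtpt}
\DT'_\beta=\Gamma(\PT_\beta),\qquad\DT'_C=\Gamma(\PT_C).
\end{equation}
This is part (a), and part (b) follows by (H4). \qed

\section{Leading exponents}

In this section we re-expand the series $y^v$ in fields $R_\theta$.

\subsection{A bound on characters}
Let $g\in G_p$ and let $V$ be a vector bundle. Choose formal coordinates
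$z_1,z_2,z_3$ at $p$ on which $G_p$ acts linearly and $g$ diagonally. The
completion of $V$ at $p$ is equivariantly isomorphic to $\C[[z]]\otimes V_p$.
A \emph{monomial} is an element $z^n\otimes e_j$, where $e_j$ runs through a
basis of $V_p$ made of eigenvectors of $g$. A \emph{staircase} is a finite set
of monomials which is closed under division by the $z_i$.

If $Q$ is a zero-dimensional quotient of $V$, then $Q(p)$ has a basis given by
a staircase: take the standard monomials for any term order. This is a basis
of eigenvectors of $g$.

\begin{lemma}\label{bound}
If $g$ is isolated, then $\tr_{p,g}([Q])=O\big((\deg Q)^{2/3}\big)$ as $Q$
runs through the zero-dimensional quotients of $V$.
\end{lemma}

\begin{proof}
By \eqref{koszul} we must bound the sum of the eigenvalues over a staircase of
size $d$. Group the monomials $z^n\otimes e_j$ according to $j$, the least
index $i$ for which $n_i$ is maximal, and the other two exponents $(k,k')$. In
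each group $n_i$ runs through an interval. The eigenvalue of $g$ on $z_i$ is
not $1$, so the sum over a group is a geometric sum and is uniformly bounded.

Fix $i,j$ and an integer $l\geq1$. If a group with $\max(k,k')\geq l$ is
nonempty, then the staircase contains more than $l$ monomials with these
values of $j,k,k'$. Thus at most $l^2+d/l$ groups with this $i$ and $j$ are
nonempty. Now take $l=\lceil d^{1/3}\rceil$.
\end{proof}

\subsection{Maximal quotients}\label{maximal}
Fix finitely many vector bundles $V_1=\OO,V_2,\ldots$ spanning $N$. Call
$\theta\colon N\to\RR$ \emph{admissible} if, for some $\epsilon>0$, the
restriction of $\theta+\epsilon\deg$ to $N_0$ is a linear combination of
functions $\tr_{p,g}$ with $g$ isolated.

Let $\theta$ be admissible. By Lemma \ref{bound} there is a constant $K$ such
that
\begin{equation}\label{proper}
\theta'(Q)\leq K-\tfrac{\epsilon}{3}\deg Q
\end{equation}
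for all $\theta'$ near $\theta$, and all zero-dimensional quotients $Q$ of the
bundles $V_j$. So $\theta'$ attains a maximum on the quotients of $V_j$, and
only finitely many classes compete for it. If $\theta'$ is close enough to
$\theta$, a quotient which maximizes $\theta'$ therefore also maximizes
$\theta$. By a \emph{perturbation} of $\theta$ we mean an injective $\theta'$
with these two properties.

The next lemma is familiar for finite-dimensional quiver representations
\cite{BKT,Fe}.

\begin{lemma}\label{vertex}
Let $\theta'$ be a perturbation of an admissible function. Then $Z(V_j)$ lies
in $R_{\theta'}$, and its leading exponent is the class of the unique
zero-dimensional quotient of $V_j$ which maximizes $\theta'$.
\end{lemma}

\begin{proof}
The first claim is \eqref{proper}. Write $V=V_j$. For subsheaves $J,J'$ of
finite colength,
\begin{equation}\label{modular}
[V/(J\cap J')]+[V/(J+J')]=[V/J]+[V/J'].
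\end{equation}
So if $V/J$ and $V/J'$ maximize $\theta'$, then so does $V/(J\cap J')$. All
three have the same class, and hence $J=J'$.

The image of a map $J\to V/J$ has $\theta'\leq0$, being a quotient of $J$, and
has $\theta'\geq0$, being a subsheaf of $V/J$. So it is zero. The tangent
space $\Hom(J,V/J)$ vanishes, the Quot scheme is a reduced point, and its
coefficient in $Z(V)$ is $\pm1$.
\end{proof}

The series lying in both $\hat R$ and $R_{\theta'}$ form a Poisson subalgebra
of each. Its fraction field is a subfield of the fraction field of $\hat R$.
It contains $R$ and all the $y^v$, and it embeds in $R_{\theta'}$. We take
leading exponents by means of this embedding, and define a homomorphism
\[L=L_{\theta'}\colon N\to N,\qquad L(v)=\lead_{\theta'}(y^v).\]
By Lemma \ref{vertex}, $L([V_j])$ is the class of the kernel of the maximizing
quotient of $V_j$. In particular $L(N_0)\subset N_0$.

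\begin{lemma}\label{leading}
\begin{itemize}
\item[(a)] The map $L$ preserves the Euler form, and so is injective.
\item[(b)] If $0\neq P\in R$, then $\lead_{\theta'}\Gamma(P)=L(\alpha)$, where
$\alpha$ is the exponent of $P$ maximizing $\theta'\circ L$.
\item[(c)] If $\Gamma(P)$ is algebraic, then $\lead_{\theta'}\Gamma(P)$ lies
in a finite set independent of $\theta$ and $\theta'$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), compare coefficients of $x^{L(u)+L(v)}$ in the identity
$\{y^u,y^v\}=\chi(u,v)y^uy^v$. It follows that the series $y^\alpha$ have
distinct leading exponents, which gives (b).

For (c), take a nontrivial relation $\sum a_i\Gamma(P)^i=0$ with $a_i\in R$.
Two of its nonzero terms must have the same leading exponent. So for some
$i\neq j$, the class $(i-j)\lead_{\theta'}\Gamma(P)$ is an exponent of $a_j$
minus an exponent of $a_i$.
\end{proof}

\section{The hard Lefschetz condition}

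Here we prove Theorem \ref{iff}.

\subsection{Transcendence of the change of variables}

\begin{prop}\label{trans}
If $\X$ is not hard Lefschetz, then $Z(c)$ is transcendental for some
$c\in N_0$.
\end{prop}

\begin{proof}
Suppose not. By Lemma \ref{leading}(c), applied to a basis of $N_0$, the maps
$L_{\theta'}|_{N_0}$ range over a finite set. Each is injective, so its image
has finite index in $N_0$. Let $Q_{\theta'}$ be the quotient of $\OO$
maximizing $\theta'$. Lemma \ref{leading}(a) gives
\[\chi\big([\OO]-[Q_{\theta'}],L_{\theta'}(c)\big)=\chi([\OO],c)
\quad\text{for all }c\in N_0.\]
It follows that, for each fixed $c\in N_0$, the number $\chi(c,Q_{\theta'})$
is bounded independently of $\theta$ and $\theta'$.

Let $p$ be a point with an isolated element. By \eqref{koszul} the structure
sheaf of the residual gerbe at $p$ has a class $c$ with $c_p\neq0$. So
$\chi(c,S_{p,\rho})\neq0$ for some $\rho$. As $G_p$ acts faithfully on
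$T_p\X$, the multiplicity of $\rho$ in $\OO/\mathfrak m_p^k$ grows like $k^3$.
Its multiplicity in $\mathfrak m_p^k/\mathfrak m_p^{k+1}$ is therefore
unbounded. Compare $\OO/\mathfrak m_p^{k+1}$ with its quotient by the
$\rho$-isotypic part of $\mathfrak m_p^k/\mathfrak m_p^{k+1}$. We see that
$\chi(c,Q)$ is unbounded on zero-dimensional quotients of $\OO$. Replacing $c$
by $-c$ if necessary, it is unbounded above.

Given $B$, choose a quotient $Q$ with $\chi(c,Q)>B$. Choose $\epsilon>0$ so
small that the admissible function $\theta=\chi(c,-)-\epsilon\deg$ has
$\theta(Q)>B$. For a perturbation $\theta'$ we obtain
\[\chi(c,Q_{\theta'})\geq\theta(Q_{\theta'})\geq\theta(Q)>B.\]
As $B$ is arbitrary this is a contradiction.
\end{proof}

\subsection{Ordinary curves}
The argument for the next lemma is the one used by Pandharipande and Thomas
\cite{PT} for irreducible classes.

\begin{lemma}\label{rational}
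If $C$ is an ordinary curve, then $(1-x^w)^2\PT_C\in R$, where
$w=[\OO_C(A)]-[\OO_C]$.
\end{lemma}

\begin{proof}
A stable pair with curve $C$ is a torsion-free sheaf $F$ of rank one on $C$
together with a point of $\PP H^0(F)$. Suppose that $H^1(F)=0$. Then
$\Ext^1(F,\OO[1])=0$, and there are no nonzero maps between $F$ and $\OO[1]$
in either direction. Writing $[E]$ for the element
$[\operatorname{Spec}\C\to\A]$ given by an object $E$, we get
\[[F]*[\OO[1]]-[\OO[1]]*[F]=(\LL-1)\,[\PP H^0(F)\to\A].\]
Apply (H1) and (H3), noting that $\nu_\A(\OO[1])=-1$. We find that
$\PP H^0(F)$ contributes $\chi(F)\,\nu_\A(F)\,x^{[F]}$ to $\PT_C$.

Each $F$ lies between $\mathfrak cF'$ and $F'$, where $F'$ is a line bundle on
the normalization of $C$ and $\mathfrak c$ is the conductor. So the sheaves
$F$ with degree in a bounded interval form a bounded family. Tensoring with
$\OO(A)$ adds $w$ to the class, and $w$ is a positive multiple of the class of
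a general point. Hence the classes $[F]$ are finite in number modulo $w$, and
$H^1(F)=0$ once $\deg F$ is large.

Let $n_\alpha$ be the integral of $\nu_\A$ over the isomorphism classes of
sheaves $F$ of class $\alpha$. Tensoring with $\OO(A)$ shows that
$n_{\alpha+w}=n_\alpha$. For $\deg\alpha\gg0$ the coefficient of $x^\alpha$ in
$\PT_C$ is $\chi(\alpha)n_\alpha$, which is affine-linear along $\alpha+\Z w$.
Since $x^\alpha x^w=x^{\alpha+w}$ the result follows.
\end{proof}

\begin{lemma}\label{curves}
For every $c\in N_0$ there is an ordinary curve $C$ such that $[\OO_C]-c$ is
neutral and the Behrend function of the Hilbert scheme is nonzero at $C$.
\end{lemma}

\begin{proof}
Lift $c$ to a combination of zero-dimensional sheaves. In the Grothendieck
group write $[\OO]-c=[U]-[U']$, with vector bundles $U$ and $U'$ of ranks
$m+1$ and $m\geq1$. Then $\det U\cong\det U'$, and $U_p\cong U'_p\oplus\C$ as
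representations for all but finitely many $p$.

Take $k\gg0$. Pushing forward to the coarse space and using Serre's theorem,
we see that a map $s\colon U'(-kA)\to U$ can take arbitrary equivariant values
at any two distinct points. Let $C$ be the locus where a general $s$ drops
rank. The locus of nontrivial stabilizers has dimension $\leq1$, and $s$ is
injective at a general point of each curve in it. So $C$ meets this locus in a
finite set. Away from it, $C$ is smooth of dimension one by Bertini's theorem.
By the Hilbert-Burch theorem $C$ is Cohen-Macaulay, hence reduced, and there
is an exact sequence
\[0\lra U'(-kA)\lra U\lra I_C(mkA)\lra0 .\]
Taking fibres shows that $[\OO_C]-c$ is neutral. Taking
$\operatorname{ch}_2$ shows that $C$ is nonempty for large $k$.

Consider the triples $(s,p,p')$, where $p\neq p'$ are points with trivial
stabilizer at which $s$ drops rank. They form an irreducible variety, since it
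fibres over the pairs $(p,p')$ with irreducible fibres of constant dimension.
Monodromy therefore acts transitively on all ordered pairs of components of
$C$, including pairs of equal components. So $C$ is irreducible, and is an
ordinary curve.

Being ordinary is an open condition. Thus we may replace $C$ by a general
point of an irreducible component $Y$ of the Hilbert scheme containing it. By
definition \cite{Be}, the Behrend function at such a point is $(-1)^{\dim Y}$
times the sum of the multiplicities of those components of the normal cone
whose image is $Y$. This is not zero.
\end{proof}

\subsection{Proof of Theorem \ref{iff}}
If $\X$ is hard Lefschetz and $C$ is ordinary, then all exponents of $\PT_C$
are neutral, so (i) implies (ii) by \eqref{dtpt}. Lemma \ref{rational} shows
that (ii) implies (iii), and (iii) trivially implies (iv). Proposition
\ref{trans} shows that (v) implies (i).

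It remains to show that (iv) implies (v). Let $N'\subset N$ be the subgroup of
neutral classes. Let $K'\subset K$ be the fields generated by the $x^v$ with
$v\in N'$ and with $v\in N'+N_0$ respectively. Choose $c_1,\ldots,c_m\in N_0$
giving a basis of the free abelian group $(N'+N_0)/N'$. Then $K$ has
transcendence degree $m$ over $K'$.

Take curves $C_i$ for the classes $c_i$ as in Lemma \ref{curves}. The series
$f_i=\PT_{C_i}$ lie in $K$ by Lemma \ref{rational}. By (H3) the Hilbert scheme
and the space of stable pairs agree near $C_i$. So $f_i$ has a unique exponent
of least degree, namely $[\OO_{C_i}]$, and this is congruent to $c_i$ modulo
$N'$. The products $x^vf_1^{k_1}\cdots f_m^{k_m}$ with $v\in N'$ thus have
distinct lowest terms. Hence the $f_i$ are algebraically independent over
$K'$, and form a transcendence basis of $K$.

It follows that each $x^c$ with $c\in N_0$ is algebraic over
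$K'(f_1,\ldots,f_m)$. Apply $\Gamma$, which fixes $K'$. By \eqref{dtpt} the
series $y^c$ is algebraic over $K'(\DT'_{C_1},\ldots,\DT'_{C_m})$. So (iv)
implies that $Z(c)=x^c/y^c$ is algebraic. \qed

\section{Fixed curve classes}

Theorem \ref{class} is a consequence of the following statement, which holds
for all Calabi-Yau orbifolds and all classes.

\begin{prop}\label{central}
Let $h\in G_p$ be isolated and central, and let $\beta\in N_1$. If
$\DT'_\beta$ is algebraic, then $\tr_{p,h}(\alpha)=0$ for every exponent
$\alpha$ of $\PT_\beta$.
\end{prop}

Indeed, in Theorem \ref{class}, (i) implies (ii) by \eqref{dtpt}, and (ii)
implies (iii) by (H4). Clearly (iii) implies (iv). Given (iv), all traces of
an exponent of $\PT_\beta$ vanish, by Proposition \ref{central} and
multi-regularity. This is (i).

To prove the proposition we construct a sequence of admissible functions whose
maximizing quotients can be found exactly.

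\subsection{A family of admissible functions}
Let $r$ be the order of $h$ and $\zeta$ a primitive $r$-th root of unity.
Write $hz_i=\zeta^{a_i}z_i$ with $0<a_i<r$. The sum of the $a_i$ is $r$ or
$2r$. Replacing $\zeta$ by $\zeta^{-1}$ if necessary, we can assume
\[a_1+a_2+a_3=r.\]
In particular $r\geq3$. Define polynomials
\[\Pi=\prod_{i=1}^3\frac{1-t^{a_i}}{1-t},\quad \mu=(1-t^2)\Pi,\quad
\kappa=\tfrac12(1+6t+t^2)\Pi,\quad u_i=\frac{\mu}{1-t^{a_i}},\]
and denote their coefficients of $t^e$ by $\mu_e$, $\kappa_e$ and $u_{i,e}$.
Both $\mu$ and $\kappa$ have degree $r-1$. We have $\mu_{r-1-e}=-\mu_e$, and
$\kappa_e>0$ for $0\leq e<r$. The polynomial $u_i$ has degree $r-1-a_i$ and
nonnegative coefficients. Logarithmic differentiation of
$\mu=(1+t)(1-t)^{-2}\prod(1-t^{a_i})$ gives
\begin{equation}\label{ode}
t\,\frac{d\mu}{dt}+\sum_i a_iu_i
=\Big(r+\frac{t}{1+t}+\frac{2t}{1-t}\Big)\mu
=\big(r-\tfrac12\big)\mu+\kappa .
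\end{equation}

Fix an integer $b$. Let $f$ be $\mu$ or $\kappa$, and let $Q$ be a
zero-dimensional sheaf supported at $p$. Put
\begin{align*}
\langle f,Q\rangle
&=\sum_{e=0}^{r-1}f_e\cdot\dim\ker\big(h-\zeta^{b+e}\,|\,Q(p)\big)\\
&=\frac1r\sum_{l=0}^{r-1}\zeta^{-bl}f(\zeta^{-l})\tr\big(h^l\,|\,Q(p)\big).
\end{align*}
If $h^l$ is neither trivial nor isolated then $\Pi(\zeta^{-l})=0$. By
\eqref{koszul} we can therefore extend this to a real-valued homomorphism on
$N$, by setting
\begin{equation}\label{extend}
\langle f,v\rangle=\frac{f(1)|G_p|}{r}\deg(v)
+\frac1r\sum_{h^l\text{ isolated}}
\frac{\zeta^{-bl}f(\zeta^{-l})}{\prod_i(1-\zeta^{la_i})}\,\tr_{p,h^l}(v).
\end{equation}
Since $\mu(1)=0$ and $\kappa(1)>0$, the functions
\[\theta_k=-\langle\mu,-\rangle-\frac{1}{kr}\langle\kappa,-\rangle,
\qquad k=1,2,\ldots\]
are admissible. They are negative on nonzero zero-dimensional sheaves
supported away from $p$.

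\subsection{The maximizing quotients}
Let $V$ be a vector bundle. Grade $\C[z]\otimes V_p$ by giving $z_i$ weight
$a_i$, and giving the $\zeta^{b+d}$-eigenspace of $V_p$ weight $d$, for
$0\leq d<r$. Then $h$ acts in weight $w$ by $\zeta^{b+w}$. The grading is
$G_p$-invariant because $h$ is central. Discarding the weights $\geq kr$
therefore defines a zero-dimensional quotient $Q_k(V)$ of $V$.

For $v\in N$ let $m_d(v)$ be the virtual dimension of the
$\zeta^{b+d}$-eigenspace of $h$ on $v_p$. Put $s_d=r-\tfrac12-d$.

\begin{lemma}\label{flow}
The sheaf $Q_k(V)$ is the unique zero-dimensional quotient of $V$ which
maximizes $\theta_k$. Moreover
\begin{align*}
\langle\mu,Q_k(V)\rangle&=-2\sum_{d=0}^{r-1} m_d(V)\sum_{j=0}^{k-1}(s_d+jr),\\
\langle\kappa,Q_k(V)\rangle&=2\sum_{d=0}^{r-1} m_d(V)\sum_{j=0}^{k-1}(s_d+jr)^2.
\end{align*}
\end{lemma}

\begin{proof}
Consider the monomials belonging to one basis vector of $V_p$, of weight $d$.
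Those of weight $jr+e$ with $0\leq e<r$ form the $j$-th \emph{layer}. On this
layer put $s=s_d+jr$. Since $0<s_d<r$, we have $0<s<kr$ if $j<k$, and $s>kr$
if $j\geq k$.

We define a nonnegative flow on monomials. From the monomial with exponent $n$
and weight $jr+e$, send the amount
\[a_i(n_i+1)\,u_{i,e}/s\]
to its product with $z_i$. As $u_{i,e}=0$ when $e+a_i\geq r$, nothing flows
between different layers. Now $u_{i,e}-u_{i,e-a_i}=\mu_e$ and
$\sum a_in_i=jr+e-d$. So by \eqref{ode} the net outflow at this monomial is
\begin{align}
\frac1s\sum_i a_i\big((n_i+1)u_{i,e}-n_iu_{i,e-a_i}\big)
&=\frac1s\Big((jr-d)\mu_e+e\mu_e+\sum_ia_iu_{i,e}\Big)\notag\\
&=\mu_e+\kappa_e/s.\label{outflow}
\end{align}

A maximizing quotient $Q$ must be supported at $p$. Let $\Lambda$ be a
staircase giving a basis of $Q(p)$. Nothing flows into $\Lambda$ from outside,
so summing \eqref{outflow} gives
\[\theta_k(Q)=-(\text{total flow leaving }\Lambda)
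+\sum_{\Lambda}\kappa_e\Big(\frac1s-\frac1{kr}\Big).\]
The summands are positive on the layers $j<k$, and negative on the others. The
union of the layers $j<k$ is a staircase which no flow leaves. So it is the
only staircase on which the right-hand side is maximal. Thus $Q_k(V)$
maximizes $\theta_k$, and all maximizing quotients have the same degree.
Uniqueness follows from \eqref{modular}.

It remains to sum $\mu_e$ and $\kappa_e$ over the $j$-th layer. The monomials
of weight $w$ are counted by the coefficient of $t^{w-d}$ in
$1/\prod(1-t^{a_i})$. Since $\mu_e=-\mu_{r-1-e}$, the sum of the $\mu_e$ is
minus the coefficient of $t^{jr+r-1-d}$ in
\[\frac{\mu}{\prod(1-t^{a_i})}=\frac{1+t}{(1-t)^2}=\sum_{m\geq0}(2m+1)t^m.\]
So this sum is $-2s$. The net outflows \eqref{outflow} sum to zero over a
layer, and hence the sum of the $\kappa_e$ is $2s^2$.
\end{proof}

By Lemmas \ref{vertex} and \ref{flow}, all perturbations of $\theta_k$ give
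the same map $L$, which we call $L_k$. It satisfies
$L_k[V_j]=[V_j]-[Q_k(V_j)]$. Set
\[S_i(v)=\sum_d m_d(v)\,s_d^{\,i},\qquad \sigma_b(v)=S_2(v)/r-S_1(v).\]
If $\alpha\in N_{\leq1}$ then $S_0(\alpha)=\operatorname{rk}\alpha=0$.
Extending the formulae of Lemma \ref{flow} by linearity, we obtain
\begin{align}
\langle\kappa,L_k\alpha\rangle
&=\langle\kappa,\alpha\rangle-2kS_2(\alpha)-2rk(k-1)S_1(\alpha),\label{grow}\\
\theta_k(L_k\alpha)
&=2\sigma_b(\alpha)-\langle\mu,\alpha\rangle
-\frac{\langle\kappa,\alpha\rangle}{kr}.\label{limit}
\end{align}

\begin{lemma}\label{fourier}
For $\alpha\in N_{\leq1}$ one has
\[\sigma_b(\alpha)=-\frac1r\sum_{l=1}^{r-1}\zeta^{-bl}\,
\frac{1+\zeta^{-l}}{(1-\zeta^{-l})^2}\,\tr_{p,h^l}(\alpha).\]
Moreover $\sigma_b=\langle\mu,-\rangle$ on $N_0$.
\end{lemma}

\begin{proof}
We have $r\sigma_b=\sum_d m_d\,\phi(d)$ with $\phi(d)=s_d(s_d-r)$. Regard
$\phi$ as a function on $\Z/r$. Its second difference is $2-r$ at $d=0$ and
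$d=r-1$, and is $2$ elsewhere. So for an $r$-th root of unity $\xi\neq1$,
\[(\xi^{-1}-2+\xi)\sum_d\phi(d)\xi^d=-r(1+\xi^{-1}).\]
That is, $\sum\phi(d)\xi^d=-r(1+\xi)/(1-\xi)^2$. The formula follows by
Fourier inversion, the term $l=0$ being zero because $\alpha$ has rank zero.

On $N_0$ only the isolated powers $h^l$ contribute. For these, with
$\xi=\zeta^{-l}$,
\[\frac{\mu(\xi)}{\prod(1-\xi^{-a_i})}=-\xi^{r}\,\frac{1+\xi}{(1-\xi)^2}
=-\frac{1+\xi}{(1-\xi)^2}.\]
The second claim follows on comparing with \eqref{extend}.
\end{proof}

\subsection{Proof of Proposition \ref{central}}
Write $\PT_\beta=P/D$ as in (H4). We may assume that $P\neq0$. The exponents
of $D$ are neutral, so it is enough to prove the claim for the exponents of
$P$. For the same reason $\Gamma(P)=D\cdot\DT'_\beta$, which is algebraic.

Fix $b$. For each $k$, apply Lemma \ref{leading}(b) to a sufficiently close
perturbation of $\theta_k$. The leading exponent of $\Gamma(P)$ is then
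$L_k\alpha_k$, where $\alpha_k$ is an exponent of $P$ maximizing
$\theta_k\circ L_k$. Along an infinite subsequence, $\alpha_k$ has a constant
value $\alpha$.

By \eqref{limit}, $\alpha$ maximizes $2\sigma_b-\langle\mu,-\rangle$ among the
exponents of $P$. These exponents all lie in the coset $\beta$, on which
$\sigma_b-\langle\mu,-\rangle$ is constant by Lemma \ref{fourier}. So $\alpha$
maximizes $\sigma_b$.

On the other hand, Lemma \ref{leading}(c) shows that $L_k\alpha$ stays in a
finite set along the subsequence. By \eqref{grow} this forces
$S_1(\alpha)=S_2(\alpha)=0$, and so $\sigma_b(\alpha)=0$.

We have shown that $\sigma_b(\alpha')\leq0$ for every exponent $\alpha'$ of
$P$ and every integer $b$. By Lemma \ref{fourier} these numbers sum to zero as
$b$ runs through $\Z/r$, so they all vanish. The Fourier coefficient with
$l=1$ therefore vanishes too. Since $r\geq3$ we have $1+\zeta^{-1}\neq0$, and
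hence $\tr_{p,h}(\alpha')=0$. \qed

\subsection{An example}\label{example}
Let $\X$ be the hypersurface
\[Y^2=X^3+f_{12}(z_1,z_2,z_3)X+f_{18}(z_1,z_2,z_3)\]
in the weighted projective stack $\PP(1,1,1,6,9)$, where $f_{12}$ and $f_{18}$
are general forms of the indicated degrees. It is a Calabi-Yau orbifold. Its
only orbifold point $p$ is given by $z_1=z_2=z_3=0$, where $\mu_3$ acts by
scalars.

The curves cut out by two independent linear forms in the $z_i$ are integral,
have degree $1/3$ with respect to $\OO(1)$, and are parameterized by $\PP^2$.
On any other integral curve the map $(z_1:z_2:z_3)$ is nonconstant, so the
degree is at least $1$. Thus these are the only Cohen-Macaulay curves of
degree $1/3$. They all have class
\[\alpha=[\OO]-2[\OO(-1)]+[\OO(-2)].\]
A stable pair of class $\alpha$ must therefore be $\OO\to\OO_C$ for one of
these curves. The tangent space at such a point is $H^0(\OO_C(1))^{\oplus2}$,
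which has dimension two. Hence $\Hilb^\sharp(\alpha)\cong\PP^2$ and
$\PT(\alpha)=3$.

For a generator $h$ of $\mu_3$ we have
$\tr_{p,h}(\alpha)=(1-\omega)^2\neq0$, with $\omega$ a primitive cube root of
unity. Let $\beta\in N_1$ be the image of $\alpha$. By Proposition
\ref{central} the series $\DT'_\beta$ is transcendental in the variables $x$,
although by Theorem \ref{main} it is rational in the variables $y$.

\begin{thebibliography}{99}

\bibitem{AJ} R. Anderson and D. Joyce, The Pandharipande-Thomas rationality
conjecture for superpositive curve classes on projective complex 3-manifolds,
arXiv:2604.05664.

\bibitem{BKT} P. Baumann, J. Kamnitzer and P. Tingley, Affine
Mirkovi\'c-Vilonen polytopes, Publ. Math. IH\'ES 120 (2014).

\bibitem{BCR} S. Beentjes, J. Calabrese and J. Rennemo, A proof of the
Donaldson-Thomas crepant resolution conjecture, Invent. Math. 229 (2022),
arXiv:1810.06581.

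\bibitem{Be} K. Behrend, Donaldson-Thomas type invariants via microlocal
geometry, Ann. of Math. 170 (2009).

\bibitem{Br} T. Bridgeland, Hall algebras and curve-counting invariants,
J. Amer. Math. Soc. 24 (2011), arXiv:1002.4374.

\bibitem{B1} T. Bridgeland, An introduction to motivic Hall algebras,
Adv. Math. 229 (2012).

\bibitem{B2} T. Bridgeland, Scattering diagrams, Hall algebras and stability
conditions, Algebr. Geom. 4 (2017).

\bibitem{BCY} J. Bryan, C. Cadman and B. Young, The orbifold topological
vertex, Adv. Math. 229 (2012).

\bibitem{Fe} J. Fei, Combinatorics of $F$-polynomials, Int. Math. Res. Not.
(2023).

\bibitem{JS} D. Joyce and Y. Song, A theory of generalized Donaldson-Thomas
invariants, Mem. Amer. Math. Soc. 217 (2012).

\bibitem{Kr} A. Kresch, On the geometry of Deligne-Mumford stacks, in
Algebraic Geometry, Seattle 2005, Proc. Sympos. Pure Math. 80 (2009).

\bibitem{KV} A. Kresch and A. Vistoli, On coverings of Deligne-Mumford stacks
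and surjectivity of the Brauer map, Bull. London Math. Soc. 36 (2004).

\bibitem{KLT} N. Kuhn, H. Liu and F. Thimm, Wall-crossing for invariants of
equivariant 3CY categories, arXiv:2512.23012.

\bibitem{Na} K. Nagao, Donaldson-Thomas theory and cluster algebras,
Duke Math. J. 162 (2013).

\bibitem{Ob} G. Oberdieck, On reduced stable pair invariants, Math. Z. 289
(2018).

\bibitem{PT} R. Pandharipande and R. P. Thomas, Stable pairs and BPS
invariants, J. Amer. Math. Soc. 23 (2010).

\bibitem{Pa} J. Pardon, Universally counting curves in Calabi-Yau threefolds,
arXiv:2308.02948.

\bibitem{Re} M. Reineke, Poisson automorphisms and quiver moduli,
J. Inst. Math. Jussieu 9 (2010).

\bibitem{Ri} A. Ricolfi, The DT/PT correspondence for smooth curves,
Math. Z. 290 (2018).

\bibitem{To} Y. Toda, Hall algebras in the derived category and higher rank DT
invariants, Algebr. Geom. 7 (2020).

\bibitem{Yo} B. Young, Generating functions for colored 3D Young diagrams and
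the Donaldson-Thomas invariants of orbifolds, with an appendix by J. Bryan,
Duke Math. J. 152 (2010).

\end{thebibliography}
\end{document}
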